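\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\St}{\mathcal S}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathtt p}
\newcommand{\cd}{\mathsf{CD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\de}{\mathop{}\!\mathrm d}
\newcommand{\Leb}{\mathscr L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
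\numberwithin{equation}{section}

\title{\textbf{Curvature-dimension condition and flag curvature\\ of the Teichm\"uller metric}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study curvature bounds for the Teichm\"uller metric, a Finsler metric which in general is neither smooth nor strongly convex. First, we prove that the Teichm\"uller space of surfaces of genus $g$ with $n$ punctures, endowed with the Masur--Veech measure, satisfies the curvature-dimension condition $\cd(K,N)$ for every $N>6g-6+2n$ and a suitable $K<0$. The same holds for the moduli space. Second, we compute the flag curvature in the directions of the principal stratum. We show that it lies in $[-4,8]$ for all $g$ and $n$, and that it takes both signs in large genus. Both results come from a factorization of the Jacobian of the exponential map.
\end{abstract}

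\tableofcontents

\section{Introduction}

The curvature-dimension condition $\cd(K,N)$ of Sturm \cite{Sturm} and Lott--Villani \cite{LV} uses optimal transport to express that a metric measure space has Ricci curvature at least $K$ and dimension at most $N$. For smooth and strongly convex Finsler metrics, Ohta \cite{Ohta09} identified it with a lower bound on the weighted Ricci curvature. He then verified it for the Hilbert and Funk metrics of convex domains \cite{Ohta13}.

For another classical Finsler metric, the Teichm\"uller metric, the problem has to our knowledge remained open. Most of what is known about its curvature concerns upper bounds. It is the Kobayashi metric \cite{Royden}, and every geodesic lies in an isometric copy of the hyperbolic plane of curvature $-4$. Still, it is not negatively curved in the sense of Busemann \cite{Masur75}, and its thin parts resemble products with the sup-distance \cite{Minsky}. Two difficulties stand in the way of a lower bound. The moduli space is not compact, so estimates have to be uniform as the surface degenerates. Moreover, by Royden's computation \cite{Royden}, the dual norm is not $C^{1,1}$ at quadratic differentials with multiple zeros. Thus the norm is not strongly convex, and the smooth theory does not apply even on compact sets.

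The lack of strong convexity can destroy curvature bounds. Borza, Magnabosco, Rossi and Tashiro \cite{BMRT} proved that a sub-Finsler Heisenberg group whose norm is not strongly convex violates even the measure contraction property $\MCP(K,N)$, for all $K$ and $N$. Their idea is to extract from the Jacobian of the exponential map a \emph{reduced Jacobian}, to expand it in the moments of a positive measure, and to decide the validity of a curvature bound from its logarithmic derivative. This derivative blows up when a geodesic \emph{crosses} a direction where the dual norm is singular.

In this paper we examine that obstruction in Teichm\"uller space, where the outcome is the opposite one. Geodesics preserve the orders of the zeros, so they may stay in the singular directions but never cross them. Throughout, $\T=\T_{g,n}$ has complex dimension $d:=3g-3+n\geq1$, $\di$ is the Teichm\"uller distance, and $\m$ is its Holmes--Thompson volume. Up to a constant, $\m$ is the projection of the Masur--Veech measure.

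\begin{theorem}\label{thm:CD}
There is a constant $C=C(g,n)$ such that, for every $N\in(2d,\infty)$, the metric measure space $(\T,\di,\m)$ satisfies the $\cd(K,N)$ condition with
\[
K=-C\,\frac{N-1}{N-2d}.
\]
The same is true for the moduli space, with the quotient distance and measure.
\end{theorem}

Consequently, the Brunn--Minkowski, Bishop--Gromov and local Poincar\'e inequalities \cite{Sturm,Rajala} hold on both spaces, with constants that do not deteriorate in the thin part. One cannot expect $K=0$, since balls in $\T_{g,0}$ grow exponentially \cite{ABEM}.

The proof starts from a factorization of the Jacobian (Proposition \ref{prop:jacobian}). One factor is a reduced Jacobian, which depends only on the Hodge norm. The other is a \emph{distortion factor} $D$, the ratio between the volumes of the unit balls of the $L^1$ norm and of the Hodge norm. An optimal plan can be concentrated on singular directions, so the factorization is needed on non-generic strata as well. A symplectic dimension count singles out the strata that can occur (Lemma \ref{lem:lagrangian}).

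The reduced Jacobian is governed by the spectral measure of a self-adjoint contraction (Proposition \ref{prop:spectral}). The leading term of the reduced Jacobian of \cite{BMRT} is the variance of a positive measure. Here a variance appears too, and it computes the flag curvature.

\begin{theorem}\label{thm:flag}
In every direction of the principal stratum, the flag curvatures of the Teichm\"uller metric belong to $[-4,8]$, and the value $-4$ is attained. Moreover, given $\varepsilon>0$, the spaces $\T_{g,0}$ and $\T_{0,n}$ have flags of curvature larger than $2-\varepsilon$, for all sufficiently large $g$ and $n$.
\end{theorem}

Theorem \ref{thm:flag} does not imply Theorem \ref{thm:CD}, because in Finsler geometry the flag curvature alone does not control the measure. The main work is to estimate $D$, which is unbounded even over a fixed surface. We show that $\log D$ is nevertheless uniformly Lipschitz and semiconcave along geodesics (Theorem \ref{thm:distortion}). To do so we write its derivative, up to bounded terms, as an integral over the Voronoi graph of the flat surface. Each edge contributes a bounded amount, whatever its length.

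The closest earlier works are the following. Rees \cite{Rees} computed the second derivative of $\di$ and proved that $\di$ is $C^2$, a result that we use. Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} estimated the Jacobian of polar coordinates by means of the Hodge norm, building on Forni's variational formula \cite{Forni}, in order to find the asymptotic volume of large balls. Comparisons involving the Hodge norm near the boundary of the principal stratum are due to Frankel \cite{Frankel} and to Kahn and Wright \cite{KW}. None of these works gives a Ricci bound. The spectral representation in Proposition \ref{prop:spectral} is borrowed from the theory of composite conductors \cite{GP}, and the description of curvature as a matrix Schwarzian derivative comes from \cite{AG,APD}.

We make no attempt to optimize the constant in Theorem \ref{thm:CD}, and Theorem \ref{thm:flag} leaves a gap.

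\begin{question}
Is the flag curvature of the Teichm\"uller metric always at most $2$?
\end{question}

\section{Preliminaries}

The letter $C$ denotes positive constants that depend only on $g$ and $n$.

\subsection{The $\cd(K,N)$ condition}

Geodesics are minimizing, have constant speed and are defined on $[0,1]$. We write $e_t(\gamma):=\gamma_t$. An \emph{optimal geodesic plan} is a probability measure $\Xi$ on geodesics such that $(e_0,e_1)_\#\Xi$ is optimal for the cost $\di^2$. For $K<0$, $N>1$ and $\theta>0$, put
\[
\sigma^{(t)}_{K,N}(\theta):=\frac{\sinh(t\theta\sqrt{-K/N})}{\sinh(\theta\sqrt{-K/N})},\qquad
\tau^{(t)}_{K,N}(\theta):=t^{1/N}\sigma^{(t)}_{K,N-1}(\theta)^{1-1/N},\qquad \tau^{(t)}_{K,N}(0):=t.
\]

\begin{definition}
A metric measure space satisfies $\cd(K,N)$ if any two probability measures $\rho_0\m$ and $\rho_1\m$ with finite second moment are joined by an optimal geodesic plan $\Xi$ such that $(e_t)_\#\Xi=\rho_t\m$ and
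\[
\int\rho_t^{1-\frac1{N'}}\de\m\geq\int\Big[\tau^{(1-t)}_{K,N'}(\di(\gamma_0,\gamma_1))\,\rho_0(\gamma_0)^{-\frac1{N'}}+\tau^{(t)}_{K,N'}(\di(\gamma_0,\gamma_1))\,\rho_1(\gamma_1)^{-\frac1{N'}}\Big]\de\Xi(\gamma)
\]
for all $t\in[0,1]$ and $N'\geq N$.
\end{definition}

\subsection{Teichm\"uller space and its geodesics}

We refer to \cite{Hubbard,Strebel} for background. A point of $\T$ is a marked closed Riemann surface $X$ with $n$ punctures. The cotangent space at $X$ is the space $Q(X)$ of quadratic differentials that are holomorphic except for at most simple poles at the punctures. It is paired with Beltrami differentials by $\re\int q\mu$, and the dual of the Teichm\"uller norm is $\|q\|=\int_X|q|$. In local coordinates, the density of $\m$ is the Lebesgue measure of $\{\|q\|\leq1\}$ in the dual coordinates. It is positive and continuous. We denote the projection by $\p:T^*\T\to\T$.

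Let $q\neq0$, and let $\Sigma\neq\emptyset$ be the set of its zeros and of the punctures. Off $\Sigma$ there are \emph{flat coordinates} $w=x+iy$, in which $q=\de w^2$, and we write $\de A=\de x\de y$. The coordinates $e^sx+ie^{-s}y$ define a new surface with a differential $g_sq$. The geodesic flow and the exponential map are
\[
\Phi_t(q):=g_{t\|q\|}q,\qquad G_t:=\p\circ\Phi_t .
\]
We use the following classical results.

\begin{itemize}
\item[(T1)] (Teichm\"uller.) Two distinct points are joined by a unique geodesic. It has the form $t\mapsto G_t(q)$ for a unique $q\neq0$, which depends continuously on the endpoints. In particular, geodesics do not branch.
\item[(T2)] (Earle \cite{Earle}, Rees \cite{Rees}.) The distance $\di$ is $C^2$ off the diagonal. For $t>0$, the differential of $\di(\p(q),\cdot)$ at $G_t(q)$ is $\Phi_t(q)/\|q\|$.
\item[(T3)] (Bers, Ahlfors--Weill.) For every $X$ there is a holomorphic map $\mathcal B$, from the open unit ball of Beltrami differentials on $X$ to a normed space $\mathbb B\cong\C^d$, which induces a global chart of $\T$. The map $\mathcal B$ and a right inverse of $\de_0\mathcal B$ are bounded by universal constants. The unit ball of the Teichm\"uller norm at $\mathcal B(\mu)$ is the image of $\{\nu:|\nu|\leq1-|\mu|^2\}$ under $\de_\mu\mathcal B$.
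\end{itemize}

\subsection{Strata and period coordinates}

Prescribing the orders of $q$ at the points of $\Sigma$ divides $T^*\T\setminus0$ into finitely many submanifolds, the \emph{strata}. The open one is called \emph{principal}. Unless $(g,n)=(1,1)$, it consists of the differentials with simple zeros and with a pole at every puncture.

Let $\hat X\to X$ be the canonical double cover on which $q=\omega^2$ for a holomorphic form $\omega$, and let $\hat\Sigma$ be the preimage of $\Sigma$. The cover is disconnected when $q$ is a square. We call \emph{odd} the objects which change sign under the deck involution. The class $[\omega]=a+ib$ in the odd cohomology $H^1_-(\hat X,\hat\Sigma;\C)$ is a local coordinate on the stratum $\St$ of $q$, see \cite{Veech}. In these coordinates $g_s(a+ib)=e^sa+ie^{-s}b$. Hence $\Phi_t$ is a diffeomorphism of each stratum.

Represent a vector of $T_q\St$ by a smooth closed odd form $\xi$ vanishing near $\hat\Sigma$. To first order in $\varepsilon$, the flat structure defined by $\omega+\varepsilon\xi$ has Beltrami differential $\varepsilon\xi^{0,1}/\omega$. Therefore, as in \cite{KW}, the complex pairing is given by
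\begin{equation}\label{eq:pairing}
\big(\phi,\de\p(\xi)\big)=\frac i4\int_{\hat X}\frac\phi\omega\wedge\xi,\qquad\phi\in Q(X).
\end{equation}
We set
\[
V:=H^1_-(\hat X;\R),\qquad V_{\rm rel}:=\ker\big(H^1_-(\hat X,\hat\Sigma;\R)\to V\big),\qquad 2h:=\dim V,\qquad r:=\dim V_{\rm rel}.
\]
The space $V$ carries the symplectic form $\{\alpha,\beta\}:=\frac12\int_{\hat X}\alpha\wedge\beta$ and the Hodge inner product $\{\alpha,*\beta\}$, and the two induce the same volume. Relative classes and their images in $V$ are denoted by the same letter. For instance, $\|q\|=\{a,b\}$.

\section{The Jacobian of the exponential map}

\subsection{Admissible differentials}

Let $\Omega$ be the space of odd meromorphic $1$-forms on $\hat X$ with at most simple poles, all in $\hat\Sigma$. Let $\Omega_0$ be the $h$-dimensional subspace of holomorphic forms, with the inner product $\langle\eta,\eta'\rangle:=\frac i4\int_{\hat X}\eta\wedge\bar\eta'$. Elements of $V_{\rm rel}$ are represented by $\de f$, with $f$ odd and locally constant near $\hat\Sigma$. We define
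\[
\res:\Omega\to V_{\rm rel}^*\otimes\C,\qquad(\res\eta)(\de f):=\int_{\hat X}\eta\wedge\de f .
\]
By Stokes' theorem this is a constant multiple of $\sum_{p\in\hat\Sigma}f(p)\operatorname{Res}_p\eta$. Residues can be prescribed freely, provided that their sum on each component vanishes. So $\res$ is onto with kernel $\Omega_0$, and $\dim\Omega=h+r$.

If $\eta\in\Omega$, then $\eta^2$ descends to $X$ with at most double poles. At a point of $\Sigma$ where $q$ has order $k\geq-1$, the identity $(\omega\eta)^2=q\eta^2$ gives
\begin{equation}\label{eq:order}
\operatorname{ord}(\omega\eta)\geq\lceil k/2\rceil-1 .
\end{equation}
Hence $\omega\Omega\subset Q(X)$ and $h+r\leq d$.

\begin{definition}
The differential $q$ is \emph{admissible} if $h+r=d$, that is, if $\omega\Omega=Q(X)$.
\end{definition}

Admissibility is preserved by affine deformations of the flat structure. On the principal stratum $2h+r=2d$, so there $r=0$ and $h=d$.

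\begin{lemma}\label{lem:lagrangian}
The restriction to a stratum $\St$ of the symplectic form of $T^*\T$ is preserved by $\Phi_t$. Up to sign, it equals
\begin{equation}\label{eq:symplectic}
(\alpha+i\beta,\alpha'+i\beta')\mapsto\{\alpha,\beta'\}-\{\alpha',\beta\}.
\end{equation}
If $T_q\St$ contains a Lagrangian subspace $\Lambda$ of $T_q(T^*\T)$, then $q$ is admissible and $V_{\rm rel}\otimes\C\subset\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:pairing} with $\phi=q$, the Liouville form restricts to $-\frac12(\{a,\de b\}+\{b,\de a\})$. Its differential gives \eqref{eq:symplectic}, and $\Phi_t$ changes it by the exact form $t\|q\|\de\|q\|$. The form \eqref{eq:symplectic} is non-degenerate on $V\otimes\C$, so the image of $\Lambda$ there has real dimension at most $2h$. Thus
\[
2d=\dim\Lambda\leq2h+\dim\big(\Lambda\cap(V_{\rm rel}\otimes\C)\big)\leq2h+2r\leq2d,
\]
and all these inequalities are equalities.
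\end{proof}

On the principal stratum, \eqref{eq:symplectic} shows that the Liouville measure is a constant multiple of the Lebesgue measure in period coordinates, cf.\ \cite{Masur95}. This identifies $\m$ with the projection of the Masur--Veech measure, up to a constant.

Fix a basis $\nu_1,\dots,\nu_r$ of $V_{\rm rel}$, and keep it fixed along affine deformations. A basis $\eta_1,\dots,\eta_d$ of $\Omega$ is \emph{adapted} if $\eta_1,\dots,\eta_h$ span $\Omega_0$ and $\res\eta_{h+1},\dots,\res\eta_d$ is the basis dual to $(\nu_k)$.

\begin{definition}
The \emph{distortion factor} of an admissible differential $q$ is
\begin{equation}\label{eq:D}
D(q):=\det\big(\langle\eta_j,\eta_k\rangle\big)_{j,k\leq h}\cdot\Leb^{2d}\Big(\Big\{c\in\C^d:\Big\|\sum_jc_j\,\omega\eta_j\Big\|\leq1\Big\}\Big),
\end{equation}
where $(\eta_j)$ is an adapted basis. A change of adapted basis multiplies the two factors by reciprocal amounts.
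\end{definition}

\subsection{The reduced Jacobian}

Let $*_s$ be the Hodge star on $V$ determined by $g_sq$, and consider the inner product $e^{2s}\{\cdot,*_s\cdot\}$. Choose a basis of $V$ consisting of $a/\sqrt{\|q\|}$ and of a basis of $V^\perp:=\{\alpha:\{\alpha,b\}=0\}$. Since $e^{2s}*_sa=b$, the inner product has a matrix of the form $\diag(1,S(s))$. We put
\[
\tilde S(s):=\diag(s,S(s)).
\]

\begin{prop}\label{prop:jacobian}
Let $\Lambda\subset T_q\St$ be Lagrangian in $T_q(T^*\T)$. Let $\J_t$ be the Jacobian of $\de G_t|_\Lambda$, with respect to $\m$ and to a fixed volume on $\Lambda$. Then there are $c>0$ and real $2h\times2h$ matrices $\mathsf A,\mathsf B$, with $\mathsf A^\top\mathsf B$ symmetric, such that
\[
\J_t=c\,e^{-2hs}\,D(g_sq)\,|\J_R(s)|,\qquad\J_R(s):=\det\big(\mathsf B-\tilde S(s)\mathsf A\big),\qquad s=t\|q\| .
\]
\end{prop}

We call $\J_R$ the \emph{reduced Jacobian}.

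\begin{proof}
By Lemma \ref{lem:lagrangian}, $q$ is admissible and $\Lambda$ has a basis made of the vectors $\nu_k$, $i\nu_k$ and of $2h$ further vectors $\alpha_k+i\beta_k$. We claim that the images under $\de\p$ of any such list span a parallelepiped of $\m$-volume
\begin{equation}\label{eq:volume}
c\,D(q)\,\big|\det(\beta_k-*\alpha_k)_k\big|,
\end{equation}
where $c=c(h,r)$ and the determinant refers to the symplectic volume of $V$.

Indeed, take an adapted basis with $\eta_1,\dots,\eta_h$ orthonormal. The volume is $D(q)$ times the absolute value of the real determinant of the pairings \eqref{eq:pairing} with the differentials $\omega\eta_j$. The vectors $\nu_k,i\nu_k$ pair trivially with $\Omega_0$, and they give a constant block with $\eta_{h+1},\dots,\eta_d$. The class $\alpha+i*\alpha$ is holomorphic, so $\alpha+i\beta$ and $i(\beta-*\alpha)$ have the same pairings with $\Omega_0$. Finally, $\gamma\mapsto(\int\eta_j\wedge\gamma)_{j\leq h}$ is a fixed multiple of an isometry from $V$ to $\C^h$. This proves \eqref{eq:volume}.

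Differentiating $\Phi_t$ in period coordinates, we find
\[
\de\Phi_t(\alpha+i\beta)=e^s(\alpha+\kappa a)+ie^{-s}(\beta-\kappa b),\qquad\kappa:=\frac s{\|q\|}\big(\{\alpha,b\}+\{a,\beta\}\big).
\]
On $V_{\rm rel}\otimes\C$ we have $\kappa=0$, and $\de\Phi_t$ has determinant $1$. For the other vectors, the quantity that enters \eqref{eq:volume} at $g_sq$ is
\begin{equation}\label{eq:field}
e^{-s}\big(\beta-e^{2s}*_s\alpha-2\kappa b\big).
\end{equation}
Let $(\alpha^1,\alpha^\perp)$ be the coordinates of $\alpha$ in the chosen basis, and let $(\beta^1,\beta^\perp)$ be those of $\{\cdot,\beta\}$ in the dual basis. Put
\[
\tilde\alpha:=(\alpha^1+\beta^1,\alpha^\perp),\qquad\tilde\beta:=\big(\tfrac12(\beta^1-\alpha^1),\beta^\perp\big).
\]
Under the identification $\gamma\mapsto\{\cdot,\gamma\}$, the vector \eqref{eq:field} has coordinates
\begin{equation}\label{eq:field2}
e^{-s}\big(\beta^1-\alpha^1-2s(\alpha^1+\beta^1),\ \beta^\perp-S(s)\alpha^\perp\big)=e^{-s}\diag(2,I)\big(\tilde\beta-\tilde S(s)\tilde\alpha\big).
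\end{equation}
Let $\mathsf A$ and $\mathsf B$ have columns $\tilde\alpha_k$ and $\tilde\beta_k$. The form \eqref{eq:symplectic} equals $\tilde\alpha\cdot\tilde\beta'-\tilde\alpha'\cdot\tilde\beta$ and vanishes on $\Lambda$, so $\mathsf A^\top\mathsf B$ is symmetric.
\end{proof}

We now describe $S$. An odd real $1$-form can be written as $\theta=\theta_x\de x+\theta_y\de y$, where $\omega=\de x+i\de y$ and $\theta_x,\theta_y$ are functions on $X$. Let $\Pi$ be the $L^2$-orthogonal projection onto the differentials of odd $W^{1,2}$ functions. The operator
\[
\mathsf Rf:=2\big(\Pi(f\de y)\big)_y-f
\]
on $L^2(X,\de A;\R)$ is self-adjoint, with $\|\mathsf R\|\leq1$. For $\alpha\in V$, let $\theta^\alpha$ be its harmonic representative, and let $f_\alpha:=\theta^\alpha_y$.

\begin{prop}\label{prop:spectral}
For $\alpha\in V^\perp$, let $\varsigma_\alpha$ be the spectral measure of $\mathsf R$ associated with $f_\alpha$. Then
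\begin{equation}\label{eq:spectral}
S'(s)(\alpha,\alpha)=4\int_{-1}^1\frac{\de\varsigma_\alpha(z)}{(\cosh2s+z\sinh2s)^2}.
\end{equation}
In particular, $S'$ is positive definite and $-4S'\leq S''\leq4S'$.
\end{prop}

\begin{proof}
Harmonic forms minimize the energy in their class, and the range of $\Pi$ is invariant under quasiconformal maps. Hence
\[
S(s)(\alpha,\alpha)=\min\Big\{\int_X(\theta_x^2+e^{4s}\theta_y^2)\de A:\ \theta\in\theta^\alpha+\operatorname{ran}\Pi\Big\}.
\]
The minimizer satisfies $\Pi(\theta+(e^{4s}-1)\theta_y\de y)=0$ and $\Pi\theta=\theta-\theta^\alpha$. Taking $y$-components, we obtain
\[
f_\alpha=\theta_y+\tfrac12(e^{4s}-1)(1+\mathsf R)\theta_y=e^{2s}(\cosh2s+\mathsf R\sinh2s)\theta_y .
\]
By minimality $S'(s)(\alpha,\alpha)=4e^{4s}\|\theta_y\|_2^2$, which is \eqref{eq:spectral}. If $f_\alpha=0$, the holomorphic function $\theta^\alpha_x-i\theta^\alpha_y$ is real, hence constant, and $\alpha\in\R a\cap V^\perp=\{0\}$. Finally, the logarithmic derivative in $s$ of the integrand in \eqref{eq:spectral} lies in $[-4,4]$.
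\end{proof}

\section{Bounds on the flag curvature}

In this section $q$ is principal and $\|q\|=1$. Near $q$ the dual norm $\{a,b\}$ is smooth. Its Hessian along $Q(X)$ is $\phi\mapsto\int(\im(\phi/q))^2\de A$, which vanishes only on $\R q$. So the metric is smooth and strongly convex near the corresponding direction, and its flag curvatures are defined. Put
\[
\mathcal F:=\{f_\alpha:\alpha\in V^\perp\}=\{\re(\phi/q):\phi\in Q(X)\}\subset L^2(X,\de A;\R).
\]

\begin{prop}\label{prop:flag}
The flag curvatures in the direction of $q$ are the numbers
\[
-4+12\dist(\mathsf Rf,\mathcal F)^2,\qquad f\in\mathcal F,\quad\|f\|_2=1 .
\]
\end{prop}

\begin{proof}
In a parallel orthonormal frame, the Jacobi fields $\de G_s(\xi)$ solve $j''+\mathsf Kj=0$. Here $\mathsf K$ is symmetric and annihilates the velocity. The flag curvatures are the values of its quadratic form on unit vectors orthogonal to the velocity.

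By \eqref{eq:field2}, there are invertible matrices $M(s)$ such that $j=M(\tilde\beta-\tilde S\tilde\alpha)$, where $\tilde\alpha,\tilde\beta\in\R^{2d}$ are arbitrary. Thus both $M$ and $M\tilde S$ solve the Jacobi equation, which gives $2M'\tilde S'+M\tilde S''=0$. Differentiating, we get
\[
M^{-1}\mathsf KM=-M^{-1}M''=\tfrac12\tilde S'''(\tilde S')^{-1}-\tfrac34\big(\tilde S''(\tilde S')^{-1}\big)^2 .
\]
Choose a basis $(\alpha_j)$ of $V^\perp$ such that the functions $f_j:=2f_{\alpha_j}$ are orthonormal, and let $\mathsf M_k:=(\langle\mathsf R^kf_i,f_j\rangle)_{i,j}$. By \eqref{eq:spectral},
\[
S'(0)=I,\qquad S''(0)=-4\mathsf M_1,\qquad S'''(0)=24\mathsf M_2-8I.
\]
So $\mathsf K(0)$ has the same eigenvalues as $\diag\big(0,-4I+12(\mathsf M_2-\mathsf M_1^2)\big)$. The variance $\mathsf M_2-\mathsf M_1^2$ is the matrix of the quadratic form $f\mapsto\dist(\mathsf Rf,\mathcal F)^2$ on $\mathcal F$.
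\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
The bounds follow from Proposition \ref{prop:flag} and $\|\mathsf R\|\leq1$. Since $\de y$ is harmonic, $\mathsf R1=-1$, and the constant functions give the value $-4$.

To find positive curvature, suppose that $X\setminus\Sigma$ contains an embedded flat disk $\{|w|<\varrho\}$. Let $v:=(\varrho^2-|w|^2)^2$ on the disk and $v:=0$ elsewhere, and put $\chi:=\Delta v$. Functions in $\mathcal F$ are harmonic on the disk, so $\chi\perp\mathcal F$. Moreover $\chi\de y=\de(\partial_yv)+*\de(\partial_xv)$, whence $\mathsf R\chi=2\partial_y^2v-\chi$. Integrating by parts and using the mean value property, for $f\in\mathcal F$ we find
\[
\langle\mathsf Rf,\chi\rangle=\tfrac23\pi\varrho^6\,\partial_y^2f(0),\qquad\|\chi\|_2^2=\tfrac{64}3\pi\varrho^6 .
\]
Hence some flag has curvature at least
\begin{equation}\label{eq:positive}
-4+12\,\frac{\langle\mathsf Rf,\chi\rangle^2}{\|\chi\|_2^2\,\|f\|_2^2}=-4+\frac{\pi\varrho^6\,\big(\partial_y^2f(0)\big)^2}{4\|f\|_2^2}.
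\end{equation}

On the sphere punctured at the $n$-th roots of unity, with $n\geq7$, take
\[
q:=\frac{1-(z/2)^{n-4}}{1-z^n}\de z^2,\qquad\phi:=\frac{z^2}{1-z^n}\de z^2,\qquad f:=\re\frac\phi q .
\]
Then $q$ is principal. As $n\to\infty$, we have $q\to\de z^2$ and $\phi/q\to z^2$ locally uniformly in the unit disk. So every $\varrho<1$ is eventually allowed, and $\partial_y^2f(0)\to-2$. The mean of $|1-z^k|^{-1}$ on the circle $|z|=t$ is at most a universal multiple of $\min\{1,t^{-k}\}(1+\log^+|1-t|^{-1})$. Apply this bound to $1-z^n$ on $|z|<3/2$, and to $1-(z/2)^{n-4}$ on $|z|>3/2$. It shows that
\[
\lim_{t\uparrow1}\ \limsup_{n\to\infty}\int_{|z|>t}\frac{|\phi|^2}{|q|}=0 .
\]
Therefore $\|f\|_2^2\to\int_{|z|<1}(\re z^2)^2=\pi/6$, and \eqref{eq:positive} tends to $-4+6\varrho^6$. This settles the case of $\T_{0,n}$.

For $\T_{g,0}$, take $n=2g+2$ and pull back $q$, $f$ and $v$ to the double cover branched at the punctures. The resulting differential has $4g-4$ simple zeros, and the left-hand side of \eqref{eq:positive} does not change.
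\end{proof}

\section{Estimates on the distortion factor}

This section is devoted to the following result.

\begin{theorem}\label{thm:distortion}
For every admissible $q$, the function $\psi(s):=\log D(g_sq)$ is $C$-Lipschitz on $\R$ and satisfies $\psi''\leq C$ in the sense of distributions.
\end{theorem}

We work on the Teichm\"uller disk of $q$. For $|\lambda|<1$, the coordinates $w_\lambda:=w+\lambda\bar w$ define a surface $X_\lambda$ with a differential $q_\lambda=\omega_\lambda^2$, and we put
\[
u(\lambda):=\log D(q_\lambda).
\]
Let $E:=\{\phi/q:\phi\in Q(X)\}\subset L^1(X,\de A)$ and $E_0:=\{\eta/\omega:\eta\in\Omega_0\}\subset E\cap L^2(X,\de A)$. Then $\|Fq\|=\|F\|_1$, and the inner product of $\Omega_0$ becomes that of $L^2$. A prime denotes the derivative in a flat coordinate.

For a linear map $L:E\to L^1$, we define a generalized trace by
\[
\Theta(L):=\frac12\Big(\int_Ee^{-\|F\|_1}\de F\Big)^{-1}\int_E\Big(\int_XLF\,\frac{\bar F}{|F|}\de A\Big)e^{-\|F\|_1}\de F .
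\]
Non-zero elements of $E$ vanish only on null sets. So, by dominated convergence,
\begin{equation}\label{eq:Theta0}
\log\int_Ee^{-\|F+\lambda LF\|_1}\de F=\log\int_Ee^{-\|F\|_1}\de F-2\re\big(\lambda\Theta(L)\big)+o(\lambda).
\end{equation}
The functional $\Theta$ is linear, and it satisfies
\begin{equation}\label{eq:Theta}
|\Theta(L)|\leq d\,\|L\|_{L^1\to L^1},\qquad\Theta(L)=\tr L\quad\text{if }L(E)\subset E .
\end{equation}
The first property holds because $\|F\|_1$ has mean $2d$ for the weight $e^{-\|F\|_1}$. The second follows from \eqref{eq:Theta0} by a change of variables.

\subsection{Local estimates on flat surfaces}

Fix $p\in X\setminus\Sigma$ and a flat coordinate $w$ centered at $p$. Let $\delta=\delta(p)$ be the flat distance from $p$ to $\Sigma$. The inverse of $w$ extends to a local isometry $\iota:\{|w|<\delta\}\to X\setminus\Sigma$. We define a neighborhood $B_p$ of $p$ by distinguishing two cases.

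If $\iota$ is injective on $\{|w|<\delta/8\}$, we let $B_p:=\iota(\{|w|<\delta/16\})$.

Otherwise, $\iota$ is invariant under a map $w\mapsto\pm w+c$ which sends a point of $\{|w|<\delta/8\}$ to a different one. The sign is $+$, as otherwise $\iota$ would not be locally injective at their midpoint. So $p$ lies on a closed trajectory, of length $\ell<\delta/4$. This trajectory lies in a maximal flat cylinder, both of whose boundary components meet $\Sigma$ \cite[\S9]{Strebel}. The cylinder thus extends for at least $\delta-\ell/2$ on each side of $p$. We let $B_p$ be the subcylinder that extends for $\delta/4$ on each side.

In both cases $B_p\subset\iota(\{|w|<\delta/2\})$. The point of the next three lemmas is that the circumference $\ell$ does not appear in them.

\begin{lemma}\label{lem:cauchy}
If $F$ is holomorphic on $B_p$, then $|F'(p)|\leq C\delta^{-3}\int_{B_p}|F|\de A$.
\end{lemma}

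\begin{proof}
For a disk this is Cauchy's estimate. For a cylinder, rotate $w$ so that $F=\sum_kc_ke^{2\pi ikw/\ell}$. For $k\neq0$,
\[
\int_{B_p}|F|\de A\geq\ell|c_k|\int_{-\delta/4}^{\delta/4}e^{-2\pi ky/\ell}\de y=\frac{\ell^2|c_k|}{\pi|k|}\sinh\frac{\pi|k|\delta}{2\ell}.
\]
Since $|F'(p)|\leq2\pi\ell^{-1}\sum_k|kc_k|$, it remains to note that $\sum_{k\geq1}k^2/\sinh(\pi k\delta/2\ell)\leq C(\ell/\delta)^3$ when $\delta/\ell>4$.
\end{proof}

We need two Cauchy kernels, one suited to the $L^2$ norm and one to the $L^1$ norm. Let $p^\pm\in\hat X$ be the lifts of $p$ at which $\omega=\pm\de w$. If $\hat X$ is connected, let $\eta_p$ be the meromorphic form with imaginary periods whose only poles are simple poles at $p^\pm$, with residues $\pm1$. It is odd by uniqueness. If $\hat X$ is disconnected, fix $p_0\in\Sigma$ once and for all. Define $\eta_p$ in the same way on the component of $p^+$, with the lift of $p_0$ in place of $p^-$, and extend it as an odd form. In both cases $\Psi_p:=\eta_p/\omega$ is a function on $X$, and $\Psi_p=1/w+O(1)$ near $p$.

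\begin{lemma}\label{lem:green}
We have $\int_X\Psi_p\bar F\de A=0$ for all $F\in E_0$, and $\int_{B_p}|\Psi_p|\de A\leq C\delta$.
\end{lemma}

\begin{proof}
We can write $\re\eta_p=\de\mathcal G$, where $\mathcal G$ is harmonic with logarithmic singularities. For $\eta\in\Omega_0$, Stokes' theorem gives $\int\eta_p\wedge\bar\eta=2\int\de\mathcal G\wedge\bar\eta=0$.

On each component of $\hat X$, the flux of $\mathcal G$ through a regular level set is $2\pi$. So the $|\eta_p|^2$-area of $\{t_1<\mathcal G<t_2\}$ is $2\pi(t_2-t_1)$. Consider a primitive of $\eta_p$ on an embedded disk without poles. If it covers univalently a disk of radius $\rho$, then $\pi\rho^2\leq4\pi\rho$, so $\rho\leq4$. By Bloch's theorem, $|\Psi_p(z)|\leq C/\varrho$ whenever $z$ is the center of an embedded flat disk of radius $\varrho$ in $X\setminus(\Sigma\cup\{p\})$.

If $B_p$ is a disk, we can take $\varrho=\dist(z,p)$. If $B_p$ is a cylinder, its area is $\ell\delta/2$ and we can take $\varrho=\min\{\dist(z,p),\ell/2\}$. Integration over $B_p$ gives the claim.
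\end{proof}

Let $\varpi$ be a universal covering of the punctured surface by the unit disk, with $\varpi(0)=p$, and put $R:=|(w\circ\varpi)'(0)|$. The Poincar\'e series of $(w\circ\varpi)'(0)\,z^{-1}\de z^2$ is an integrable quadratic differential $\Psi_p^*q$, holomorphic off $p$ and the punctures. It satisfies
\begin{equation}\label{eq:poincare}
\Psi^*_p=\frac1w+O(1)\ \text{ near }p,\qquad\|\Psi_p^*\|_1\leq R\int_{|z|<1}\frac1{|z|}=2\pi R .
\end{equation}
By \eqref{eq:order}, $\Psi_p-\Psi_p^*\in E$.

\begin{lemma}\label{lem:hyperbolic}
If $c\in\C$ and $F\in E+c\Psi_p^*$, then $\int_{B_p}|F|\de A\leq C\frac\delta R\big(\|F\|_1+|c|R\big)$.
\end{lemma}

\begin{proof}
Put $\varepsilon:=\delta/R$ and $\mathcal N:=\|F\|_1+|c|R$. We may assume that $\varepsilon$ is smaller than any given universal constant. The lift of $\iota$ through $\varpi$ is injective, because a holomorphic quadratic differential on a disk has no geodesic loops \cite[\S14]{Strebel}. Its derivative at $0$ has modulus $1/R$. By Koebe's theorem, $B_p\subset\varpi(\{|z|\leq2\varepsilon\})$.

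By the collar lemma, $p$ has a neighborhood $U$ with a conformal coordinate $\zeta$, vanishing at $p$, of one of two types. Either $U=\{|\zeta|<m\}$ with $m=1$, or $U=\{|\im\zeta|<m\}/\Z$ with $m\geq1$. In both cases the hyperbolic metric on $U$ is comparable to $|\de\zeta|/m$, with universal constants. In particular $|\de w/\de\zeta|\leq CR/m$ at $p$. On $U$ we write
\[
Fq=\big(c'k(\zeta)+f(\zeta)\big)\de\zeta^2,
\]
where $k(\zeta)$ is $1/\zeta$ or $\pi\cot\pi\zeta$ respectively, $f$ is holomorphic, and $|c'|\leq C\mathcal N/m$.

Since $\int_U|k|\leq Cm$, we have $\int_U|f|\leq C\mathcal N$. A disk of radius $m/2$ in the $\zeta$-plane covers each point of $U$ at most $m+1$ times. So the mean value inequality gives $|f|\leq C\mathcal N/m$ for $|\zeta|<m/2$. Finally, $B_p$ lies in the image in $U$ of $\{|\zeta|<C\varepsilon m\}$, and the integral of $1+|k|$ over this image is at most $C\varepsilon m$. Hence $\int_{B_p}|F|\de A\leq C\varepsilon\mathcal N$.
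\end{proof}

\begin{prop}\label{prop:rankone}
The map $L_p:E\to L^1$, $L_pF:=F'(p)\Psi_p$, satisfies $|\Theta(L_p)|\leq C\delta(p)^{-2}$.
\end{prop}

\begin{proof}
Write $\Psi_p=\Psi_p^*+(\Psi_p-\Psi_p^*)$ and use \eqref{eq:Theta}. By Lemmas \ref{lem:cauchy} and \ref{lem:hyperbolic}, $|F'(p)|\leq C\delta^{-2}R^{-1}\|F\|_1$ for $F\in E$. By \eqref{eq:poincare}, the map $F\mapsto F'(p)\Psi_p^*$ therefore has norm at most $C\delta^{-2}$. The remaining map is an endomorphism of $E$, with trace $(\Psi_p-\Psi_p^*)'(p)$. By Lemmas \ref{lem:green} and \ref{lem:hyperbolic}, $\int_{B_p}|\Psi_p-\Psi^*_p|\de A\leq C\delta$. So Lemma \ref{lem:cauchy} bounds this trace by $C\delta^{-2}$.
\end{proof}

\subsection{The first derivative}

\begin{prop}\label{prop:first}
The function $u$ is differentiable, and $|\nabla u|\leq C$ on $\{|\lambda|\leq1/2\}$.
\end{prop}

\begin{proof}
We have $w_\lambda+\lambda'\bar w_\lambda=(1+\bar\lambda\lambda')w_{\lambda''}$, with $\lambda''=(\lambda+\lambda')/(1+\bar\lambda\lambda')$. Moreover, multiplying $\omega$ by a constant $c$ multiplies $D$ by $|c|^{-2d}$. Since $q$ is an arbitrary admissible differential, it is therefore enough to prove the statement at $\lambda=0$.

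\smallskip
\emph{Step 1: the derivative as a difference of traces.} Near a point of $\Sigma$ of order $k$, with $w$ centered at that point, $z_\lambda:=w_\lambda^{2/(k+2)}$ is a coordinate on $X_\lambda$. The charts $(\lambda,w_\lambda)$ and $(\lambda,z_\lambda)$ make $(X_\lambda)$ a holomorphic family. As $\res$ is holomorphic and onto, we can choose adapted bases $F_j(\lambda)\omega_\lambda$ which are holomorphic in these charts. We arrange that the functions $F_j:=F_j(0)$, $j\leq h$, are orthonormal.

As functions on the fixed surface $X$, the $F_j(\lambda)$ depend holomorphically on $\lambda$ in $L^1$, and in $L^2$ when $j\leq h$. Define a linear map $T:E\to L^1$ by $TF_j:=\partial_\lambda F_j(0)$. The area form of $q_\lambda$ is $(1-|\lambda|^2)\de A$, and the unit ball of a norm on $\C^d$ has volume $\frac1{(2d)!}\int e^{-\|c\|}\de c$. Hence \eqref{eq:D} and \eqref{eq:Theta0} show that $u$ is differentiable at $0$, with
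\begin{equation}\label{eq:du}
\partial_\lambda u(0)=\Theta_0(T)-\Theta(T),\qquad\text{where}\quad\Theta_0(L):=\sum_{j\leq h}\int_XLF_j\,\bar F_j\de A .
\end{equation}
Differentiating the Beltrami equation $\partial_{\bar w}F_j(\lambda)=\lambda\partial_wF_j(\lambda)$, we also get $\partial_{\bar w}TF=F'$ on $X\setminus\Sigma$.

\smallskip
\emph{Step 2: decomposition of $T$.} Let $\mathcal V$ be the Voronoi graph of $\Sigma$, namely the set of points with at least two shortest segments to $\Sigma$, cf.\ \cite{MS}. It is a compact graph, disjoint from $\Sigma$, with straight edges and with vertices of valence at least $3$. Its complement consists of one disk around each point of $\Sigma$. By Euler's formula it has at most $3(2g-2+|\Sigma|)\leq C$ edges.

On each disk let $w$ be the flat coordinate centered at the point of $\Sigma$, which is defined up to sign, and put
\[
T_1F:=\bar w\,F' .
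\]
Along an edge, the two determinations of $w$ have the form $w$ and $w-e$, for a constant $e\neq0$, and both have modulus $\delta$. Thus, in a suitable arc-length parameter $t$ on the edge,
\begin{equation}\label{eq:edge}
\delta^2=|e|^2/4+t^2 .
\end{equation}
The function $T_1F$ jumps by $\bar eF'$ across the edge. So the distribution $\partial_{\bar w}T_1F$ is the sum of $F'$ and of a measure $\vartheta F'\de t$ on $\mathcal V$, with $|\vartheta|=|e|/2$. We set
\[
T_2:=-\frac1\pi\int_{\mathcal V}\vartheta(p)\,L_p\de t(p),\qquad T_3:=T-T_1-T_2 .
\]
Since $\partial_{\bar w}\Psi_p$ is $\pi$ times the Dirac mass at $p$, the function $T_3F$ is holomorphic on $X\setminus\Sigma$.

We claim that $T_3(E)\subset E_0$. Near a point of $\Sigma$ write $F_j(\lambda)=\sum_lc_l(\lambda)z_\lambda^l$. Then
\[
(T-T_1)F_j=\sum_l\partial_\lambda c_l(0)\,z_0^l .
\]
The forms $F_j(\lambda)\omega_\lambda$ have at most simple poles, with residues independent of $\lambda$. It follows that $\big((T-T_1)F_j\big)\omega$ is holomorphic near $\hat\Sigma$. The same holds for $(T_2F_j)\omega$, except possibly for simple poles over $p_0$ in the disconnected case. So $(T_3F_j)\omega$ has at most one simple pole on each component. By the residue theorem it has none, which proves the claim.

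\smallskip
\emph{Step 3: conclusion.} By the claim, $\Theta_0(T_3)=\tr T_3=\Theta(T_3)$, so $T_3$ does not contribute to \eqref{eq:du}.

By Lemma \ref{lem:green} and Fubini's theorem, $\Theta_0(T_2)=0$. By Proposition \ref{prop:rankone} and \eqref{eq:edge},
\[
|\Theta(T_2)|\leq C\sum_{\rm edges}\int_\R\frac{|e|}{|e|^2/4+t^2}\de t\leq C .
\]

Finally, Lemma \ref{lem:cauchy} gives $|T_1F(p)|=\delta(p)|F'(p)|\leq C\delta(p)^{-2}\int_{B_p}|F|\de A$. A ball of center $z$ and radius $\delta(z)$ has area at most $\pi\delta(z)^2$. If $z\in B_p$, then $\dist(z,p)<\delta(z)\leq\frac32\delta(p)$. Hence the kernel $\delta(p)^{-2}\mathbf 1_{B_p}(z)$ has bounded integral in each variable. By Schur's test, $\|T_1F\|_1\leq C\|F\|_1$ on $E$ and $\|T_1F\|_2\leq C\|F\|_2$ on $E_0$. Therefore $|\Theta_0(T_1)|+|\Theta(T_1)|\leq C$.
\end{proof}

\subsection{The second derivative}

\begin{proof}[Proof of Theorem \ref{thm:distortion}]
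We split $u$ into a harmonic function and two terms that can be estimated directly.

The classes of the odd holomorphic forms on $\hat X_\lambda$ make up a subspace of $V\otimes\C$ which depends holomorphically on $\lambda$. The Hermitian form $\frac i4\int\eta\wedge\bar\eta$ is positive on it and negative on $\overline{\Omega_0}$, so this subspace is a graph over $\Omega_0$. Hence we can choose holomorphic adapted bases such that $\eta_1(0),\dots,\eta_h(0)$ are orthonormal and
\[
[\eta_j(\lambda)]=[\eta_j(0)]+\sum_{k\leq h}Z_{jk}(\lambda)\,[\overline{\eta_k(0)}],\qquad j\leq h .
\]
Here $Z$ is holomorphic and $Z(0)=0$. The Gram matrix in \eqref{eq:D} is $I-ZZ^*>0$, so $\|Z(\lambda)\|\leq|\lambda|$ by the Schwarz lemma. By Cauchy's estimates, $u_1:=\log\det(I-ZZ^*)$ has first and second derivatives bounded by $C$ on $\{|\lambda|\leq1/2\}$.

Next we use the chart of (T3) based at $X$. The surface $X_\lambda$ corresponds to $\mu_\lambda:=\lambda\bar q/|q|$. So the norm at $X_\lambda$ of a constant covector $c\in\mathbb B^*$ is
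\[
n_c(\lambda)=\sup_{\|\nu\|_\infty\leq1}(1-|\lambda|^2)\re c\big(\de_{\mu_\lambda}\mathcal B(\nu)\big).
\]
By (T3), $\|c\|_{\mathbb B^*}\leq Cn_c(0)$. By Cauchy's estimates, each function in the supremum has first and second derivatives bounded by $Cn_c(0)$ on $\{|\lambda|\leq1/2\}$. Thus $|\nabla n_c|\leq Cn_c(0)$ and $\nabla^2n_c\geq-Cn_c(0)$, where Hessians are understood as distributions. On a disk $\{|\lambda|\leq\lambda_0\}$ of universal radius, we deduce that $\frac12n_c(0)\leq n_c\leq2n_c(0)$ and
\[
|\nabla e^{-n_c}|\leq Cn_c(0)\,e^{-n_c(0)/2},\qquad\nabla^2e^{-n_c}\leq C\big(n_c(0)+n_c(0)^2\big)e^{-n_c(0)/2}.
\]
By homogeneity, the integrals over $\mathbb B^*$ of the right-hand sides are at most $C\int e^{-n_c(\lambda)}\de c$. Hence $u_2(\lambda):=\log\int_{\mathbb B^*}e^{-n_c(\lambda)}\de c$ satisfies $|\nabla u_2|\leq C$ and $\nabla^2u_2\leq C$ on that disk.

The frame $(\omega_\lambda\eta_j(\lambda))$ and a constant frame of $\mathbb B^*$ differ by an invertible holomorphic matrix. By \eqref{eq:D}, the function $u-u_1-u_2$ is therefore harmonic. By Proposition \ref{prop:first} it is $C$-Lipschitz on $\{|\lambda|\leq\lambda_0\}$, so its Hessian is bounded by $C$ on $\{|\lambda|\leq\lambda_0/2\}$. Thus $\nabla^2u\leq C$ on this smaller disk.

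Since $e^sx+ie^{-s}y=(\cosh s)\,w_{\tanh s}$, we have $\psi(s)=u(\tanh s)-2d\log\cosh s$. This gives both estimates near $s=0$. Replacing $q$ by $g_sq$, we obtain them on all of $\R$.
\end{proof}

\section{Validity of the $\cd(K,N)$ condition}

We first combine the estimates on the two factors of the Jacobian.

\begin{prop}\label{prop:concavity}
There is $C=C(g,n)$ with the following property. Let $N'\geq N>2d$ and $K:=-C(N-1)/(N-2d)$. In the setting of Proposition \ref{prop:jacobian}, assume that $\J_t>0$ for all $t\in(0,1)$. Then
\[
\J_t^{1/N'}\geq\tau^{(1-t)}_{K,N'}(\|q\|)\,\J_0^{1/N'}+\tau^{(t)}_{K,N'}(\|q\|)\,\J_1^{1/N'},\qquad t\in[0,1].
\]
\end{prop}

\begin{proof}
We use the variable $s\in(0,\|q\|)$. The matrix $U:=-\mathsf A(\mathsf B-\tilde S\mathsf A)^{-1}$ is symmetric, and
\[
(\log|\J_R|)'=\tr(\tilde S'U),\qquad U'=-U\tilde S'U .
\]
Let $W:=(\tilde S')^{1/2}U(\tilde S')^{1/2}$, and let $W_\perp$ be obtained from $W$ by deleting the first row and column. Recall that $\tilde S'=\diag(1,S')$ and that $-4S'\leq S''\leq4S'$. With $|\cdot|$ the Hilbert--Schmidt norm, we get
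\[
W_{11}'=-(W^2)_{11}\leq-W_{11}^2,\qquad(\tr W_\perp)'\leq4\sqrt{2d}\,|W_\perp|-|W_\perp|^2 .
\]
Following \cite{Sturm}, we separate the direction of motion by writing $\J=\ell e^y$, where $\ell:=\exp\int W_{11}\de s$. The first inequality says that $\ell$ is concave. By Proposition \ref{prop:jacobian}, $y'=\psi'-2h+\tr W_\perp$. Since $(\tr W_\perp)^2\leq(2d-1)|W_\perp|^2$, Theorem \ref{thm:distortion} yields a constant $C_1=C_1(g,n)$ such that
\[
y''+\frac{(y')^2}{N'-1}\leq C_1+C_1|W_\perp|-\frac{N-2d}{N-1}|W_\perp|^2\leq C_1+\frac{C_1^2}4\,\frac{N-1}{N-2d}\leq-K
\]
in the sense of distributions, for a suitable $C$. So $f:=e^{y/(N'-1)}$ satisfies $f''+\frac K{N'-1}f\leq0$. By the maximum principle, $f$ obeys the concavity inequality with coefficients $\sigma_{K,N'-1}$ on every compact subinterval. H\"older's inequality, applied to $\J^{1/N'}=\ell^{1/N'}f^{1-1/N'}$, gives the claim on those subintervals. We reach the endpoints by continuity of $\J$.
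\end{proof}

The passage from a Jacobian inequality to optimal transport goes back to \cite{CMS}, see also \cite{Sturm,Ohta09}. We give the details, because here the geodesic flow is only known to be smooth along each stratum.

\begin{proof}[Proof of Theorem \ref{thm:CD}]
Let $\Xi$ be an optimal geodesic plan between $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$, and put $\mu_t:=(e_t)_\#\Xi$. We prove that, for every $t\in(0,1)$, we have $\mu_t=\rho_t\m$ and
\begin{equation}\label{eq:pointwise}
\rho_t(\gamma_t)^{-\frac1{N'}}\geq\tau^{(1-t)}_{K,N'}(\di(\gamma_0,\gamma_1))\,\rho_0(\gamma_0)^{-\frac1{N'}}+\tau^{(t)}_{K,N'}(\di(\gamma_0,\gamma_1))\,\rho_1(\gamma_1)^{-\frac1{N'}}
\end{equation}
for $\Xi$-a.e.\ $\gamma$. The $\cd(K,N)$ condition follows by integration.

\smallskip
\emph{Step 1: decomposition of the plan.} By Kantorovich duality \cite[Thm.~5.10]{Villani}, there are a Borel set $\Gamma$ of full measure and real Borel functions $\varphi_0,\varphi_1$ such that
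\[
\varphi_1(\gamma_1')-\varphi_0(\gamma_0)\leq\tfrac12\di^2(\gamma_0,\gamma_1')\qquad\text{for all }\gamma,\gamma'\in\Gamma,
\]
with equality if $\gamma=\gamma'$. In particular,
\begin{equation}\label{eq:monotone}
\di^2(\gamma_0,\gamma_1)+\di^2(\gamma_0',\gamma_1')\leq\di^2(\gamma_0,\gamma_1')+\di^2(\gamma_0',\gamma_1).
\end{equation}
Suppose that two geodesics satisfy \eqref{eq:monotone} and meet at a time $t\in(0,1)$. By the triangle inequality they have the same length, and following first one and then the other gives a geodesic. By (T1) they coincide. Hence $e_t$ is injective on $\Gamma$.

The constant geodesics in $\Gamma$ contribute to every $\mu_t$ the same measure $\rho\m$, with $\rho\leq\rho_0$ and $\rho\leq\rho_1$. By injectivity of $e_t$, they satisfy \eqref{eq:pointwise}. Every other geodesic has the form $\gamma_t=G_t(q_\gamma)$. Up to a null set, we divide these geodesics into countably many disjoint compact sets $\Gamma_i$. We do this so that, on each $\Gamma_i$, the differentials $q_\gamma$ lie in a single stratum and $\varphi_0(\gamma_0)$ is bounded.

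\smallskip
\emph{Step 2: regularity at intermediate times.} Fix $t\in(0,1)$ and $\bar\gamma\in\Gamma_i$. For $\gamma$ in a small neighborhood $\Gamma'$ of $\bar\gamma$ in $\Gamma_i$, consider
\[
f^+_\gamma:=\varphi_0(\gamma_0)+\frac{\di^2(\gamma_0,\cdot)}{2t},\qquad f^-_\gamma:=\varphi_1(\gamma_1)-\frac{\di^2(\cdot,\gamma_1)}{2(1-t)} .
\]
By (T2), these functions are uniformly $C^2$ in a fixed chart around $\bar\gamma_t$. So $f:=\inf_{\gamma\in\Gamma'}f^+_\gamma$ is semiconcave there. Moreover $f^-_\gamma\leq f\leq f^+_\gamma$, with equality at $\gamma_t$. Using (T2) again, we obtain in coordinates
\[
\big|f(z)-f(\gamma_t)-\Phi_t(q_\gamma)\cdot(z-\gamma_t)\big|\leq c\,|z-\gamma_t|^2,
\]
with $c$ independent of $\gamma\in\Gamma'$. Comparing two such expansions shows that $\gamma_t\mapsto\Phi_t(q_\gamma)=\de f(\gamma_t)$ is Lipschitz near $\bar\gamma_t$.

The flow is smooth on the stratum and $\Gamma_i$ is compact. Therefore the maps $H_t:\gamma_{1/2}\mapsto\gamma_t$, defined on $Y_i:=e_{1/2}(\Gamma_i)$, are Lipschitz for $t\in[0,1]$ and bi-Lipschitz for $t\in(0,1)$. Since $\mu_0\ll\m$ and $H_0\circ H_t^{-1}$ sends null sets to null sets, it follows that $\mu_t\ll\m$.

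\smallskip
\emph{Step 3: the Jacobian inequality.} By the theorems of Rademacher and Alexandrov, $\m$-a.e.\ $z\in Y_i$ is a density point at which $\gamma_{1/2}\mapsto\Phi_{1/2}(q_\gamma)$ is differentiable, with differential given in coordinates by the Hessian of $f$. The graph of this Hessian is Lagrangian and tangent to the stratum. By Lemma \ref{lem:lagrangian}, so is its image $\Lambda$ under $\de\Phi_{-1/2}$.

For a suitable volume on $\Lambda$, the Jacobian $\J_t(z)$ of $H_t$ with respect to $\m$ is that of $\de G_t|_\Lambda$, for all $t$. It is positive for every $t\in(0,1)$, because $H_t$ is bi-Lipschitz and $z$ is a density point. Thus Proposition \ref{prop:concavity} applies to $\J_t(z)$.

For $t\in(0,1)$, the area formula and the injectivity of $e_t$ give
\[
\rho_t(H_t(z))\,\J_t(z)=\rho_{1/2}(z)\qquad\text{for }\mu_{1/2}\text{-a.e.\ }z\in Y_i .
\]
For $t\in\{0,1\}$, the set $\{\J_t=0\}$ has $\m$-negligible image, so it is $\mu_{1/2}$-negligible. The area formula then gives the same relation with $\geq$ in place of equality. Inserting these relations in Proposition \ref{prop:concavity}, we obtain \eqref{eq:pointwise}.

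\smallskip
\emph{Step 4: the moduli space.} Modulo the kernel of its action, the mapping class group acts on $\T$ properly discontinuously, by measure-preserving isometries, and freely off a closed null set. The quotient measure is the image of the restriction of $\m$ to a fundamental domain.

Take an optimal geodesic plan between two absolutely continuous measures on the quotient, with densities $\bar\rho_0,\bar\rho_1$. Lift its geodesics measurably, preserving their lengths, so that they start in a Dirichlet domain at points with trivial stabilizer. The lifted plan is optimal, since the projection is $1$-Lipschitz. Its marginals are absolutely continuous, and their densities $\rho_0,\rho_1$ are bounded by the lifts of $\bar\rho_0,\bar\rho_1$.

Suppose that two lifted geodesics satisfy $\gamma_t=\chi\gamma'_t$, for some $t\in(0,1)$ and some group element $\chi$. Cyclical monotonicity in the quotient gives \eqref{eq:monotone} for $\gamma$ and $\chi\gamma'$. So $\gamma=\chi\gamma'$, and $\chi$ is the identity by the choice of the starting points. Hence the projection is injective on a set of full $\mu_t$-measure, and on this set it preserves the density. Thus \eqref{eq:pointwise} descends to the quotient.
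\end{proof}

\end{document}
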